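\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dd}{\,d}
\title{Avoidable Singularities of Closed Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a Type I singularity of a closed Ricci flow can disappear completely under an arbitrarily small smooth perturbation of the initial metric. This happens in every dimension at least five, and it cannot happen in dimension three. The five-dimensional example is modeled on asymptotically conical shrinking solitons. Without the Type I requirement, we prove that the maximal existence time is a discontinuous function of the initial metric on every closed manifold of dimension at least three. On tori and hyperbolic manifolds it jumps from a finite value to infinity.
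\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

In his 1995 survey, Hamilton \cite[Section 3]{Ham} discussed a family of dumbbell metrics on a sphere, in which the neck pinches at one end of the family and does not pinch at the other. He predicted a degenerate Type II singularity in between. This picture raises a basic question about the dependence of Ricci flow on its initial data: can a singularity vanish altogether under a small perturbation, so that the existence time jumps? The picture suggests that it can at a degenerate neckpinch. To our knowledge, no example has been proved, and it has not been known whether a Type I singularity can behave in this way.

We show that the existence time does jump, on every closed manifold of dimension at least three. Our main result is that, from dimension five on, it can jump at a Type I singularity. Thus a flow may follow a nonflat shrinking soliton down to an arbitrarily small scale and then recover without ever becoming singular.

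For a smooth metric $g$ on a closed manifold $M^n$, let $g(t)$, $0\le t<T(g)$, be the maximal solution of
\[
 \partial_tg(t)=-2\Ric(g(t)),\qquad g(0)=g.
\]
If $T(g)<\infty$, the singularity is of \emph{Type I} when $(T(g)-t)|\Rm|$ is bounded, and of \emph{Type II} otherwise. The function $T$, with values in $(0,\infty]$, is lower semicontinuous in the smooth topology; see \cite{BGI}. We call the singularity of $g$ \emph{avoidable} if there are metrics $g_i\to g$ in $C^\infty$ with $\liminf T(g_i)>T(g)$. Equivalently, $T$ is discontinuous at $g$. This is stronger than instability of the singularity model, which leaves open that the perturbed flow forms some other singularity at nearly the same time.

The known results point toward continuity. On surfaces, $T$ is given by the Gauss--Bonnet formula. For K\"ahler metrics on a fixed complex manifold, it depends continuously on the K\"ahler class, by the theorem of Tian--Zhang \cite{TZ}. In dimension three, Bamler--Kleiner \cite{BK} proved that the flow through singularities depends continuously on its initial metric, although this does not control the first singular time. For mean curvature flow, Sonnanburg \cite{Son} proved continuity of the first singular time for certain Type I mean convex flows.

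The singularities relevant here have been constructed before, but their avoidability was not addressed. Gu--Zhu \cite{GZ} and Angenent--Isenberg--Knopf \cite{AIK} produced rotationally symmetric Type II singularities on spheres. Type I singularities are modeled on nonflat gradient shrinking solitons \cite{Naber,EMT}. Angenent--Knopf \cite{AK} found doubly warped asymptotically conical shrinkers in dimensions five to nine and used them to prove nonuniqueness after a singularity. Stolarski \cite{StoAC} realized asymptotically conical shrinkers as singularity models of closed flows. He also showed that doubly warped flows of high dimension can form Type II singularities modeled on Ricci-flat cones \cite{StoII}.

Avoidable singularities are known for other equations. For supercritical semilinear heat equations, Galaktionov--V\'azquez \cite{GV} showed that the threshold solutions of Ni--Sacks--Tavantzis \cite{NST}, which are limits of global solutions, can blow up in finite time. Altschuler--Grayson \cite{AG} flowed plane curves through singularities by approximating them with space curves. Our examples are also obtained as thresholds.

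\begin{theorem}\label{thm:typeI}
For every $K>1$ there is a smooth family of metrics $g_\sigma$, $0\le\sigma\le1$, on $S^3\times S^2$ such that
\begin{enumerate}
\item $T(g_0)=1$, and the singularity of $g_0$ is of Type I;
\item $T(g_\sigma)>K$ for every $\sigma>0$;
\item there is a point $x$ such that every sequence of parabolic blow-ups of $g_0(t)$ about $(x,1)$ subconverges smoothly to an asymptotically conical gradient shrinking soliton on $\R^3\times S^2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:typeI}
Closed Ricci flows with avoidable Type I singularities exist in every dimension $n\ge5$.
\end{corollary}
\begin{proof}
Take the product of $g_\sigma$ with a flat torus.
\end{proof}

In dimension three the situation is the opposite. We do not know what happens at Type I singularities in dimension four.

\begin{theorem}\label{thm:three}
No Type I singularity of a closed three-dimensional Ricci flow is avoidable.
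\end{theorem}

If the type of the singularity is not prescribed, then neither the dimension nor the topology is an obstruction.

\begin{theorem}\label{thm:general}
Let $(M^n,h)$ be closed and connected, with $n\ge3$. Fix $0<\eta<T'<T(h)$, a nonempty open set $U\subset M$, and a $C^\infty$ neighborhood $\cV$ of $h(T')$. There is a connected $C^2$-open set $\cO$ of smooth metrics such that
\begin{enumerate}
\item for each $g\in\cO$, either $T(g)\le\eta$, or else $T(g)>T'$ and $g(T')$ is isometric to a metric in $\cV$;
\item $\cO$ contains a smooth path $g_\sigma$, $0\le\sigma\le1$, of metrics equal to $h$ outside $U$, with $g_0=h$, with $T(g_\sigma)>T'$ for $\sigma<1$, and with $T(g_1)\le\eta$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:general}
The function $T$ is continuous on the space of metrics of a closed connected $n$-manifold if and only if $n\le2$. On a torus or a closed hyperbolic manifold of dimension at least three, the set of metrics with $T=\infty$ is not closed.
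\end{corollary}
\begin{proof}
On a surface, $T=\operatorname{Area}/(4\pi\chi)$ if $\chi>0$, and $T=\infty$ otherwise. For $n\ge3$, apply Theorem~\ref{thm:general}. If $(M,h)$ is a flat torus or is hyperbolic, the stability theorems in \cite{GIK,Ye} let us choose $\cV$ to consist of metrics with $T=\infty$.
\end{proof}

\subsection{Proof ideas}

Both constructions rest on a gap: we find a path of metrics, and an interval of times at which no member of the path can first become singular. One end of the path is singular before the interval and the other survives it. Hence $T$ jumps.

For Theorem~\ref{thm:typeI} we use metrics $ds^2+\ph^2g_{S^2}+\psi^2g_{S^2}$ with monotone warping functions. The function $\psi^2-4\ph^2-2t$ is a supersolution of the heat equation. So a flow that has not pinched by a certain time has $\psi$ bounded below afterward, which gives the gap.

The main work is to prove that the singularities in this class are of Type I. A maximum principle bounds $\ph_s+\psi_s$ from below and excludes long necks. Perelman's monotonicity formula then leaves one bad blow-up limit, the Ricci-flat cone over $S^2\times S^2$. Matano--Merle \cite{MM} excluded Type II blow-up for a semilinear heat equation by counting intersections with oscillating steady states. We use the same oscillation, but Ricci flow is a system, and we can only count the zeros of $v=\log(\psi/\ph)$. We therefore rescale at the inner edge of the almost conical region and obtain an eternal solution on which $v\not\equiv0$. A second rescaling gives a nonzero solution, with boundedly many sign changes, of one of two linear equations. Neither equation has such a solution.

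For Theorem~\ref{thm:general} we attach a small conformal bubble while keeping the scalar curvature bounded below. Perelman's entropy does not detect the bubble at larger scales, and $\eps$-regularity gives the gap. The entropy estimate is a counterpart, for closed manifolds, of a theorem of Yu Li \cite{Li} on asymptotically Euclidean manifolds. The same estimate, applied between the scales of the neck and of the bubble, forces a singularity when the neck is thin.

Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:estimate} contains the Type I estimate, and Section~\ref{sec:example} contains the proof of Theorem~\ref{thm:typeI}. Theorems~\ref{thm:three} and~\ref{thm:general} are proved in Sections~\ref{sec:three} and~\ref{sec:general}.

\section{Preliminaries}\label{sec:prelim}

The flows in this section are on closed manifolds. We write $\Box=\partial_t-\Delta$, and we use Shi's derivative estimates and Hamilton's compactness theorem freely; see \cite{Ham}.

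\subsection{Entropy and conjugate heat flows}\label{sec:entropy}

A conjugate heat flow is a family of probability measures $\nu_t$ such that $\frac d{dt}\int w\dd\nu_t=\int\Box w\dd\nu_t$ for all smooth $w$. Suppose that it is defined on $[0,T)$. Put $\tau=T-t$, write $d\nu_t=(4\pi\tau)^{-n/2}e^{-f}dV$, and let $\cF=\int(R+|\nabla f|^2)\dd\nu_t$. Perelman \cite{Per} proved that $\cF'\ge\frac2n\cF^2$, so that $\tau\cF\le n/2$, and that
\begin{equation}\label{eq:mono}
 \frac d{dt}\Big(\tau\cF+\int f\dd\nu_t\Big)=2\tau\int\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2\dd\nu_t.
\end{equation}
If $\nu_{t_1}$ is a point mass, then every $1$-Lipschitz function on $(M,g(t))$ has $\nu_t$-variance at most $2(t_1-t)$, by the Poincar\'e inequality of Hein--Naber \cite{HN}.

Let $\mu(g,\tau)$ be the infimum, over functions with $\int u^2=1$, of
\[
 \cW(g,u,\tau)=\int\big(\tau(4|\nabla u|^2+Ru^2)-u^2\log u^2\big)\dd V-n-\tfrac n2\log(4\pi\tau).
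\]
We need three facts from \cite[Sections 3 and 4]{Per}. First, $\mu(g(t),\tau)\ge\mu(g(0),t+\tau)$. Second, $\mu(g,\tau)\to0$ as $\tau\downarrow0$ for fixed $g$. Third, if $\mu(g,\tau)\ge-1$ for $0<\tau\le r^2$ and $|\Rm|\le r^{-2}$, then balls of radius $r$ have volume at least $\kappa_nr^n$.

We also use the $\eps$-regularity theorem of Hein--Naber \cite{HN}, in the form given by Bamler \cite[Section 10]{Bam}. Since the pointed Nash entropy is bounded below by $\mu$, it says that for each $\eta>0$ there is $\delta(n,\eta)>0$ with
\begin{equation}\label{eq:epsreg}
 \mu(g,t)\ge-\delta,\quad 0<t<T(g)\quad\Longrightarrow\quad|\Rm|(\cdot,t)\le\eta/t.
\end{equation}

\subsection{Pseudolocality and stability}\label{sec:stability}

Perelman's pseudolocality theorem \cite[Theorem 10.3]{Per} gives constants $\Lambda_n,\delta_n>0$ with the following property. Suppose that, at time zero, $|\Rm|\le(\Lambda_nr)^{-2}$ on $B(x,\Lambda_nr)$, and that this ball has at least $1-\delta_n$ times the Euclidean volume. Then $|\Rm|(x,t)\le r^{-2}$ for $t\le r^2$, as long as the flow exists.

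Ricci flow is also stable under $C^0$ perturbations. Let smooth metrics $k_j$ converge uniformly to a smooth metric $h$, and let $t_j\to T'\in(0,T(h))$. Then $T(k_j)>t_j$ for large $j$, and $k_j(t_j)\to h(T')$ smoothly after pulling back by diffeomorphisms. For small $T'$ this follows from the estimates for Ricci--DeTurck flow in \cite{Sim,BG}. For general $T'$ it then follows from smooth dependence on the initial metric \cite{BGI}.

\subsection{Doubly warped products}\label{sec:warped}

On $S^3\times S^2$ consider smooth metrics
\[
 g=ds^2+\ph(s)^2g_{S^2}+\psi(s)^2g_{S^2},\qquad0\le s\le2L,
\]
that are invariant under $s\mapsto2L-s$. Here $\psi>0$, and $\ph$ vanishes exactly at the two ends. We call the $2$-spheres at the ends the \emph{cores}, and the hypersurface $s=L$ the \emph{equator}. Ricci flow preserves this class. By symmetry we work on the half $0\le s\le L$. Set
\[
 a=\ph_s,\quad b=\psi_s,\quad\rho=\ph+\psi,\quad m=\min\{\ph,\psi\},\quad v=\log(\psi/\ph).
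\]
Then $(a,b)=(1,0)$ on the core and $(a,b)=(0,0)$ on the equator. The eigenvalues of the curvature operator are
\begin{equation}\label{eq:curv}
 \frac{1-a^2}{\ph^2},\quad\frac{1-b^2}{\psi^2},\quad-\frac{ab}{\ph\psi},\quad-\frac{\ph_{ss}}\ph,\quad-\frac{\psi_{ss}}\psi.
\end{equation}
Unless other coordinates are specified, $\partial_t$ is taken at a fixed point of the manifold. The flow equations are
\begin{equation}\label{eq:log}
 \Box\log\ph=-\ph^{-2},\qquad\Box\log\psi=-\psi^{-2},
\end{equation}
or equivalently
\begin{equation}\label{eq:squares}
 \Box\ph^2=-2-4a^2,\qquad\Box\psi^2=-2-4b^2.
\end{equation}
Using $[\partial_t,\partial_s]=-2(\ph_{ss}/\ph+\psi_{ss}/\psi)\partial_s$, we get
\begin{equation}\label{eq:ab}
 \begin{aligned}
 a_t&=a_{ss}+\frac{2b}\psi a_s+a\Big(\frac{1-a^2}{\ph^2}-\frac{2b^2}{\psi^2}\Big),\\
 b_t&=b_{ss}+\frac{2a}\ph b_s+b\Big(\frac{1-b^2}{\psi^2}-\frac{2a^2}{\ph^2}\Big).
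 \end{aligned}
\end{equation}
The expressions in parentheses are bounded above on compact time intervals. By the maximum principle, the inequalities
\begin{equation}\label{eq:slopes}
 0\le a\le1,\qquad0\le b\le1
\end{equation}
are preserved, and they imply that $a>0$ off the equator for $t>0$.

By \eqref{eq:log}, $\Box v=\psi^{-2}(e^{2v}-1)$. We regard this as a linear equation for $v$, with the smooth potential $\psi^{-2}(e^{2v}-1)/v$. Since $v\to+\infty$ at both cores, the Sturmian theorem of Angenent \cite{Ang} shows that the number of zeros of $v(\cdot,t)$ is finite and nonincreasing for $t>0$.

\section{The Type I estimate}\label{sec:estimate}

\begin{theorem}\label{thm:estimate}
Let $g(t)$, $0\le t<T<\infty$, be a maximal flow as in Subsection~\ref{sec:warped} that satisfies \eqref{eq:slopes}. Suppose that, for some $r_0>0$ and all $t<T$,
\begin{equation}\label{eq:outer}
 \ph\ge2r_0\ \text{ on the equator},\qquad\psi\ge\ph\ \text{ on }\{\ph\ge r_0/2\}.
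\end{equation}
Then the singularity is of Type I, and $c(T-t)\le\min\psi^2\le2(T-t)$ for some $c>0$.
\end{theorem}

We fix such a flow throughout this section and consider times $t\ge T/2$. Let $Z$ bound the number of zeros of $v$ at these times. Constants may depend on the flow.

\subsection{A priori bounds}

\begin{lemma}\label{lem:curv}
We have $|\Rm|\le Cm^{-2}$.
\end{lemma}
\begin{proof}
Otherwise, choose $(x_j,t_j)$ at which $m^2|\Rm|$ attains its maximum $F_j$ over all times $t\le t_j$, with $F_j\to\infty$. Rescale so that $|\Rm|(x_j,t_j)=1$. Then $m^2(x_j,t_j)=F_j$, while $|\nabla m|\le1$ and $|\partial_tm^2|\le CF_j$. So $m^2\ge F_j/4$ and $|\Rm|\le4$ on a backward parabolic ball of fixed size. Shi's estimates bound $\nabla\Rm$ on a smaller ball.

On this ball, $(\log\ph)_s$, $(\log\psi)_s$ and the first three quantities in \eqref{eq:curv} tend to zero uniformly. The last two have bounded $s$-derivatives and, up to sign and errors tending to zero, are the derivatives of $(\log\ph)_s$ and $(\log\psi)_s$. Hence they also tend to zero. This contradicts $|\Rm|(x_j,t_j)=1$.
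\end{proof}

We will use the following consequence twice. If $r\le r_0$ is a positive constant and $m$ is bounded away from zero on $\{\ph\ge r/2\}$, then
\begin{equation}\label{eq:level}
 \inf\{a(x,t):\ph(x,t)=r,\ T/2\le t<T\}>0.
\end{equation}
Indeed, the curvature and $\partial_t\log\ph$ are bounded on $\{\ph\ge r/2\}$. For $t_1$ close to $T$, the compact set $\{0.9r\le\ph(\cdot,t_1)\le1.1r\}$ therefore contains all later level sets $\{\ph=r\}$. It misses the equator, and the flow extends smoothly to time $T$ near it. The strong maximum principle gives $a>0$ there up to time $T$.

\begin{lemma}\label{lem:slope}
There is $\delta_0\in(0,1)$ such that $\rho_s=a+b\ge\delta_0$ on $\{\ph\le r_0\}$.
\end{lemma}
\begin{proof}
By \eqref{eq:outer} and \eqref{eq:level}, we can choose $0<\delta\le1/4$ such that $a>\delta$ on the core, on $\{\ph=r_0\}$, and on $\{\ph\le r_0\}$ at time $T/2$. On these sets $F=\log(a+\delta)+\log(b+\delta)$ exceeds $\log(2\delta^2)$. At a first interior point where $F=\log(2\delta^2)$, we have $a,b\le\delta$ and $a+b>0$. With $p=a_s/(a+\delta)$, equation \eqref{eq:ab} gives
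\[
 (\partial_t-\partial_s^2)\log(a+\delta)=p^2+\frac{2b}\psi p+\frac a{a+\delta}\Big(\frac{1-a^2}{\ph^2}-\frac{2b^2}{\psi^2}\Big)\ge\frac a{\ph^2}-\frac{3b^2}{\psi^2}
\]
at this point. Adding the corresponding inequality for $b$ yields
\[
 (\partial_t-\partial_s^2)F\ge\frac{a(1-3a)}{\ph^2}+\frac{b(1-3b)}{\psi^2}>0,
\]
which is impossible. Thus $(a+\delta)(b+\delta)>2\delta^2$, and we may take $\delta_0=(\sqrt2-1)\delta$.
\end{proof}

The next lemma controls the curvature near the core, where Lemma~\ref{lem:curv} gives no information.

\begin{lemma}\label{lem:core}
Let $r(t)\in(0,r_0]$ be continuous and nonincreasing on $[t_1,T)$. Suppose that $\psi\ge2r(t)$ everywhere, and that $a$ has a positive lower bound on $\{\ph=r(t)\}$. Then $r(t)^2|\Rm|$ is bounded.
\end{lemma}
\begin{proof}
On $\{\ph\le r(t)\}$ we have $\ph\le\psi/2$. So the first expression in parentheses in \eqref{eq:ab} is positive wherever $a\le1/2$. The maximum principle gives $a\ge\delta>0$ on this region.

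Suppose that $r^2|\Rm|$ is unbounded. Choose $(x_j,t_j)$ at which it attains its maximum over $[t_1,t_j]$, with these maxima tending to infinity. Rescale so that $|\Rm|(x_j,t_j)=1$. Since $r$ is nonincreasing, a subsequence converges to a complete nonflat ancient flow of bounded curvature, which is noncollapsed at all scales by \cite[Section 4]{Per}. The rescaled $r$ and $\psi$ tend to infinity, whereas $\ph(x_j,t_j)$ stays bounded by Lemma~\ref{lem:curv}.

The limit is therefore the product of flat $\R^2$ with a rotationally symmetric ancient flow on $\R^3$ satisfying $\ph_s\ge\delta$. The latter has nonnegative curvature by the Hamilton--Ivey estimate, and it has Euclidean volume growth. But a nonflat noncollapsed ancient flow with bounded nonnegative curvature operator has asymptotic volume ratio zero \cite[Proposition 11.4]{Per}.
\end{proof}

\subsection{Rescaled limits}\label{sec:limits}

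Consider rescalings $\lambda_j^{-2}g(t_j+\lambda_j^2t)$ with $\lambda_j\to0$ and $t_j\to T$. After passing to a subsequence, their time intervals converge to an interval with interior $I=(-\infty,t_*)$, where $0\le t_*\le\infty$. By Lemma~\ref{lem:slope}, we can use $\rho$ as the spatial coordinate, on an interval that begins at the core and whose right endpoint tends to infinity. Extend $m$ by zero to smaller $\rho\ge0$.

The function $m$ is nondecreasing and $1$-Lipschitz in $\rho$. By Lemma~\ref{lem:curv}, its time derivative at fixed $\rho$ is at most $C\rho m^{-2}$ in absolute value. So $m^3$ is locally Lipschitz, uniformly in $j$. Along a subsequence, $m$ converges locally uniformly on $[0,\infty)\times I$. Let $\Omega$ be the open set on which the limit is positive. Each time slice $\Omega_t$ is empty or a half-line.

By Lemmas~\ref{lem:curv} and~\ref{lem:slope} and Shi's estimates, we may assume that $\ph,\psi,a,b$ converge smoothly on $\Omega$. We call the result a \emph{rescaled limit}. It satisfies the equations and inequalities \eqref{eq:log}--\eqref{eq:slopes}, as well as $a+b\ge\delta_0$ and $R\ge0$. On each slice, $v$ changes sign at most $Z$ times.

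By \emph{the cone} we mean the static Ricci-flat solution
\[
 \Omega=(0,\infty)\times I,\qquad\ph=\psi=\rho/2,\qquad a=b=a_0:=1/\sqrt3.
\]

\begin{lemma}\label{lem:diagonal}
If a rescaled limit has $\Omega_t\ne\emptyset$ for all $t\in I$ and $v\equiv0$, then it is the cone.
\end{lemma}
\begin{proof}
We have $m=\rho/2$ on $\Omega$, so $\Omega=(0,\infty)\times I$ by continuity. Also $\delta_0/2\le a=b\le1$. In the coordinates $(\ph,t)$, equations \eqref{eq:log} and \eqref{eq:ab} show that $e=a-a_0$ solves $e_t=\mathcal Le$, where
\[
 \mathcal L=a^2\partial_\ph^2+\frac{1-a^2}\ph\partial_\ph-\frac{3a(a+a_0)}{\ph^2}.
\]
Fix $t_1\in I$, and put $S=\ph^2+t_1-t$ and $\gamma=\delta_0/8$. For $t\le t_1$,
\[
 (\partial_t-\mathcal L)\ph^{-1}=(1+3aa_0)\ph^{-3}>0,\qquad
 (\partial_t-\mathcal L)S^\gamma\ge\big(3a(a+a_0)-3\gamma\big)S^{\gamma-1}>0.
\]
The supersolution $\ph^{-1}+S^\gamma$ tends to infinity as $\ph\to0$, as $\ph\to\infty$, and as $t\to-\infty$. Since $e$ is bounded, the maximum principle gives $|e|\le\eps(\ph^{-1}+S^\gamma)$ for every $\eps>0$. Thus $e\equiv0$.
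\end{proof}

\subsection{Exclusion of the cone}

\begin{proposition}\label{prop:cone}
The cone is not a rescaled limit.
\end{proposition}
\begin{proof}
Suppose that a sequence of rescalings converges to the cone. After translating time, we may assume that it does so for $t\in[-1,1]$. Put $Q=|v|+|a-a_0|+|b-a_0|$, and fix a small $\eta>0$.

\emph{Step 1: an eternal limit.} For the $j$th flow, let $\ell_j(t)$ be the largest $\rho\le1$ at which $Q(\rho,t)\ge\eta$. It exists for large $j$, because $v\to\infty$ at the core. The functions $\ell_j$ are positive and upper semicontinuous, and they tend to zero uniformly on $[-1,1]$. Let $\omega_j=2\sup\ell_j^2$, and let $s_j$ maximize $\ell_j(t)^2-\omega_j|t|$. Then $|s_j|\le1/2$, and
\[
 \ell_j(t)^2\le\ell_j(s_j)^2+\omega_j|t-s_j|.
\]
Rescale again, about time $s_j$, so that $\ell_j(s_j)$ becomes $1$. Since $\omega_j\to0$, we obtain a rescaled limit with $I=\R$ such that
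\begin{equation}\label{eq:trapped}
 (1,\infty)\times\R\subset\Omega,\qquad Q\le\eta\ \text{ for }\rho>1,\qquad Q(1,0)=\eta.
\end{equation}
The point $(1,0)$ lies in $\Omega$ because $|v|\le\eta$ there along the sequence.

The function $v$ does not vanish identically on any set $(\rho_1,\infty)\times\R$. Otherwise, unique continuation along time slices \cite{Miz} would give $v\equiv0$ on $\Omega$, and Lemma~\ref{lem:diagonal} would contradict $Q(1,0)=\eta$.

In the coordinates $(\rho,t)$, the equation for $v$ is
\[
 v_t=(a+b)^2v_{\rho\rho}+\Big(\frac{1+a^2}\ph+\frac{1+b^2}\psi\Big)v_\rho+\frac{e^{2v}-1}{\psi^2}.
\]
By \eqref{eq:trapped}, for $\rho\ge2$ it has the form
\begin{equation}\label{eq:almost}
 \tfrac34v_t=(1+O(\eta))v_{\rho\rho}+\frac{4+O(\eta)}\rho v_\rho+\frac{6+O(\eta)}{\rho^2}v.
\end{equation}
The coefficients satisfy scale-invariant derivative bounds independent of $\eta$.

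\emph{Step 2: choice of a point.} Write $D(\rho,\rho')=\max\{\rho/\rho',\rho'/\rho\}$. We claim that there are $k\in[0,\infty)$ and a point $(\bar\rho,\bar t)$, with $\bar\rho\ge1/\eta$ and $v(\bar\rho,\bar t)\ne0$, such that
\begin{equation}\label{eq:select}
 |v(\rho,t)|\le2|v(\bar\rho,\bar t)|\,(\rho/\bar\rho)^{-k}D(\rho,\bar\rho)\qquad(\rho\ge2,\ t\in\R).
\end{equation}
Let $k_0\in[0,\infty]$ be the supremum of the exponents $l$ for which $\rho^l|v|$ is bounded on $[2,\infty)\times\R$.

If $k_0=\infty$, choose a point at which $\rho^k|v|$ is at least half of its supremum. Then \eqref{eq:select} holds. Since $v$ is nonzero at points with arbitrarily large $\rho$, we have $\bar\rho\to\infty$ as $k\to\infty$.

If $k_0<\infty$, take $k=k_0$. For large $\rho_1$, choose a point at which the bounded function $\rho^k|v|/D(\rho,\rho_1)$ is at least half of its supremum. The inequality $D(\rho,\rho_1)\le D(\rho,\bar\rho)D(\bar\rho,\rho_1)$ gives \eqref{eq:select}. Moreover,
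\[
 \eta\bar\rho^{\,k+1}\ge\frac{\rho_1\bar\rho^{\,k}|v(\bar\rho,\bar t)|}{D(\bar\rho,\rho_1)}\ge\frac12\sup_{2\le\rho\le\rho_1,\ t\in\R}\rho^{k+1}|v|,
\]
and the right side tends to infinity with $\rho_1$. This proves the claim.

Now let $\eta\to0$ along a sequence. We may assume that the corresponding exponents $k$ either converge or tend to infinity.

\emph{Step 3: bounded exponents.} By \eqref{eq:almost}, \eqref{eq:select} and interior estimates, the functions $v(\bar\rho\rho,\bar t+\frac34\bar\rho^2t)/v(\bar\rho,\bar t)$ subconverge on $(0,\infty)\times\R$ to a solution of
\begin{equation}\label{eq:hardy}
 V_t=V_{\rho\rho}+\frac4\rho V_\rho+\frac6{\rho^2}V.
\end{equation}
It satisfies $V(1,0)=1$ and $|V|\le2\rho^{-C}$ for $\rho\le1$, and it changes sign at most $Z$ times on each slice.

Choose a compact time interval $J$ about $0$ on which $V(1,t)\ne0$. For each $t\in J$ there is an integer $i$ such that $V(\cdot,t)\ge0$ or $V(\cdot,t)\le0$ on $(0,1/i)$. These are countably many closed conditions on $t$, so by Baire's theorem one of them holds on an open subinterval $J'$. Changing the sign if necessary, we have $V\ge0$ on $(0,1/i)\times J'$. Unique continuation and the strong maximum principle give $V>0$ there.

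We now argue as in Baras--Goldstein \cite{BaGo}. Fix $t'<t''$ in $J'$. Apply the Harnack inequality on successive dyadic intervals in $\rho$; the required time steps are summable. This gives $V(\rho,t')\ge\rho^{C'}$ for small $\rho$. On the other hand, \eqref{eq:hardy} has the oscillating stationary solution $\rho^{-3/2}\sin(\frac{\sqrt{15}}2\log\rho)$. Hence, for a fixed large $\Lambda$, the operator on its right side has a positive Dirichlet eigenfunction on $[1,\Lambda]$ with eigenvalue $\lambda>0$. Comparison on $[\eps,\Lambda\eps]$ gives
\[
 \sup_{[\eps,\Lambda\eps]}V(\cdot,t'')\ge\eps^{C'}e^{\lambda(t''-t')/\eps^2}.
\]
For small $\eps$ this contradicts the polynomial upper bound.

\emph{Step 4: unbounded exponents.} In this case consider
\[
 v\big(\bar\rho e^{\xi/k},\ \bar t+\tfrac34\bar\rho^2k^{-2}t\big)/v(\bar\rho,\bar t).
\]
These functions subconverge on $\R\times\R$ to a solution of $V_t=V_{\xi\xi}$ with $V(0,0)=1$ and $|V|\le2e^{-\xi}$. Again there are at most $Z$ sign changes on each slice. The bounded function $W=e^\xi V$ solves $W_t=W_{\xi\xi}-2W_\xi+W$. Its Fourier transform in $(\xi,t)$ is supported where $i\omega=1-\zeta^2-2i\zeta$, that is, at the two points $(\zeta,\omega)=\pm(1,-2)$. Since $W$ is bounded, real and nonzero, $W=c\cos(\xi-2t+\theta)$ with $c\ne0$. This function changes sign infinitely often, a contradiction.
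\end{proof}

\subsection{Limits at the singular time}\label{sec:tangent}

If $\psi$ were bounded away from zero, then \eqref{eq:level} and Lemma~\ref{lem:core}, with $r$ constant, would bound the curvature up to time $T$. Hence $\min\psi(\cdot,t_k)\to0$ for some $t_k\uparrow T$. The minimum is attained on the core, where $\partial_t\psi^2\ge-2$ by \eqref{eq:squares}. With $\tau=T-t$, it follows that
\begin{equation}\label{eq:upper}
 \min\psi^2\le2\tau.
\end{equation}

Start a conjugate heat flow at time $t_k$ from the invariant probability measure on the two cores. Let $\nu_t$, $0\le t<T$, be a subsequential limit. By \eqref{eq:squares}, both $\int\ph^2\dd\nu_t$ and $\int\psi^2\dd\nu_t$ are at most $6\tau$. Next, $G=(\ph^2+\eps)^{-1/4}$ satisfies
\[
 \Box G\ge G^5\big(\tfrac12+a^2-\tfrac54a^2\big)\ge\tfrac14G^5.
\]
By Jensen's inequality, the positive function $(\int G\dd\nu_t)^{-4}$ has derivative at most $-1$ on $[0,T)$, so it is at least $\tau$. The same argument applies to $\psi$. Letting $\eps\to0$, we conclude that
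\begin{equation}\label{eq:moments}
 \int\rho^2\dd\nu_t\le24\tau,\qquad\int\ph^{-1/2}\dd\nu_t\le\tau^{-1/4},\qquad\int\psi^{-1/2}\dd\nu_t\le\tau^{-1/4}.
\end{equation}

\begin{proposition}\label{prop:tangent}
Consider a rescaled limit of $\lambda_j^{-2}g(T+\lambda_j^2t)$. It is a gradient shrinking soliton, and $\Omega=\{\rho>\rho_0\sqrt{-t}\}$ with $\rho_0>0$. At time $-1$, we have $(\ph,\psi)\to(0,\rho_0)$ as $\rho\downarrow\rho_0$, and the rescaled values of $\min\psi$ converge to $\rho_0$.
\end{proposition}
\begin{proof}
Let $f$ be the potential of $\nu_t$. On $\{\ph\le r_0\}$, Lemma~\ref{lem:slope} gives $dV\le C\rho^4d\rho$. The rest of the manifold has bounded volume, and $\rho\ge r_0$ there. Thus Jensen's inequality gives
\[
 \int\Big(f-\frac{\rho^2}\tau\Big)\dd\nu_t\le\log\int(4\pi\tau)^{-5/2}e^{-\rho^2/\tau}\dd V\le C.
\]
By \eqref{eq:moments} and $\tau\cF\le5/2$, the monotone quantity in \eqref{eq:mono} is bounded above. So the right side of \eqref{eq:mono} is integrable up to time $T$.

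The rescaled densities of $\nu_t$ are positive solutions of mass one, so they subconverge smoothly on $\Omega$. By \eqref{eq:moments}, no mass is lost on any slice. In particular each $\Omega_t$ is nonempty, and the strong maximum principle shows that the limiting density is positive. Hence $\Ric+\nabla^2f=g/(-2t)$ on $\Omega$.

The spherical components of this equation say that $\ph/\sqrt{-t}$ and $\psi/\sqrt{-t}$ are constant along the vector field $\partial_t-f_s\partial_s$. Its integral curves are thus the parabolas $\rho=c\sqrt{-t}$, and $m/\rho$ is constant along them. By continuity of $m$, we get $\Omega=\{\rho>\rho_0\sqrt{-t}\}$ for some $\rho_0\ge0$. At time $-1$, with $w=\ph^2\psi^2e^{-f}$, equations \eqref{eq:log} become
\begin{equation}\label{eq:ode}
 \big(w(\log\ph)_s\big)_s=w(\ph^{-2}-\tfrac12),\qquad\big(w(\log\psi)_s\big)_s=w(\psi^{-2}-\tfrac12).
\end{equation}
Also, $R+|\nabla f|^2-f$ is constant on this slice. Since $R\ge0$,
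\begin{equation}\label{eq:gradf}
 |\nabla f|^2\le f+C.
\end{equation}

Suppose that $\rho_0=0$. Measure $s$ from the vertex, which is at finite distance by Lemma~\ref{lem:slope}. By Lemma~\ref{lem:diagonal} and Proposition~\ref{prop:cone}, $v\not\equiv0$. As $v$ solves a linear second order ODE, its zeros are simple, so there are finitely many. Assume that $v>0$ near the vertex; the other case follows by exchanging $\ph$ and $\psi$. By \eqref{eq:gradf}, $f$ is bounded below, so \eqref{eq:ode} integrates to
\[
 w(\log\ph)_s=\int_0^sw(\ph^{-2}-\tfrac12),\qquad w(\log\psi)_s=\int_0^sw(\psi^{-2}-\tfrac12).
\]
Thus $v$ is decreasing near the vertex. Consequently, as $s\downarrow0$,
\[
 w(\log\psi)_s\le e^{-2v(s)}\int_0^sw\ph^{-2}\le(1+o(1))e^{-2v(s)}w(\log\ph)_s.
\]
This says that $(\psi^2)_s\le(1+o(1))(\ph^2)_s$. Integrating from the vertex gives $\limsup_{s\downarrow0}v\le0$, which is impossible for a positive decreasing function. Hence $\rho_0>0$.

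At time $-1$, one of $\ph,\psi$ tends to $0$ as $\rho\downarrow\rho_0$, and the other tends to $\rho_0$. Call the first $\alpha$ and the second $\beta$, and denote the corresponding functions on the rescaled flows by $\alpha_j,\beta_j$. We claim that $\min\beta_j(\cdot,-1)\to\rho_0$. Since $\min\ph=0$, this forces $\beta=\psi$ and finishes the proof.

The upper limit is at most $\rho_0$. If the claim fails, there are therefore $q,d>0$ with $q+d<\rho_0^2$ such that, along a subsequence, $\beta_j^2(\cdot,-1)$ takes the value $q$. Monotonicity in $s$, together with convergence on parabolas close to $\partial\Omega$, shows that $\alpha_j\to0$ uniformly on
\[
 E_j=\{|\beta_j^2-q|\le d,\ -2\le t\le-1\}.
\]
Put $H=\alpha_j^2-\eps(\beta_j^2-q)^2+t+1$. By \eqref{eq:squares} and \eqref{eq:slopes}, $\Box H\le-1+C\eps<0$ on $E_j$ for a fixed small $\eps$. For large $j$, $H$ is negative on the parabolic boundary of $E_j$. But $H\ge0$ where $t=-1$ and $\beta_j^2=q$. This contradicts the maximum principle.
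\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Proposition~\ref{prop:tangent} applies to a subsequence of any sequence $\lambda_j\to0$. Hence $\min\psi\ge2c\sqrt\tau$ for some $0<c<1/4$. With \eqref{eq:upper}, this gives the bounds for $\min\psi^2$.

It remains to bound $a$ from below on $\{\ph=c\sqrt\tau\}$ for $t$ near $T$. By \eqref{eq:moments}, the set $\{\rho\le7\sqrt\tau\}$ has $\nu_t$-measure at least $1/2$, and therefore $\ph\ge\sqrt\tau/4$ where $\rho=7\sqrt\tau$. So on $\{\ph=c\sqrt\tau\}$ we have $\rho\le7\sqrt\tau$ and $m=c\sqrt\tau$. If $a$ tended to zero along a sequence of such points, we would obtain a limit as in Proposition~\ref{prop:tangent} with $a=0$ and $\ph=c$ at a point of $\Omega_{-1}$. The strong maximum principle for \eqref{eq:ab} would give $\ph\equiv c$ on $\Omega_{-1}$, contrary to that proposition. Lemma~\ref{lem:core}, with $r(t)=c\sqrt{T-t}$, now gives the Type I bound.
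\end{proof}

\section{An avoidable conical singularity}\label{sec:example}

We need a necessary condition for survival. Suppose that a flow satisfying \eqref{eq:slopes} is smooth on $[t,t_1]$. Let $\nu$ be the conjugate heat flow starting from a point of the core at time $t_1$. By \eqref{eq:log} and Jensen's inequality, $J=\int\log\psi\dd\nu$ satisfies $J'\le-e^{-2J}$. Together with \eqref{eq:squares}, this gives
\begin{equation}\label{eq:survival}
 \exp\Big(2\int\log\psi\dd\nu_t\Big)>2(t_1-t),\qquad\int\ph^2\dd\nu_t\le6(t_1-t).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:typeI}]
Choose smooth functions $\Phi,\Psi$ on $[0,\infty)$ with $0<\Phi'\le1$ and $0\le\Psi'\le1$, such that
\[
 (\Phi,\Psi)(z)=(z,0)\quad(z\le1),\qquad(\Phi,\Psi)(z)=(z/3,\,3z/4)\quad(z\ge6).
\]
Choose a smooth function $\zeta$ on $[0,4]$, even about $2$, with $\zeta(s)=s$ on $[0,1]$ and $0<\zeta'\le1$ on $[0,2)$. For $0<\eps\le1/40$ and $0<\sigma\le5\eps$, let $\hat g_\sigma$ be the metric with
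\[
 \ph=\eps\Phi(\zeta/\eps),\qquad\psi=\eps\Psi(\zeta/\eps)+\sigma.
\]
These metrics are smooth and satisfy \eqref{eq:slopes}. On $1\le s\le3$ they lie in a compact family independent of $\eps$, and $\ph>1/3$ on the equator. By pseudolocality, there is $t_0>0$, independent of $\eps$ and $\sigma$, such that $\ph\ge1/4$ on the equator for $t\le t_0$, as long as the flow exists. Fix $\eps$ with $16K\eps^2<t_0$.

By \eqref{eq:squares} and \eqref{eq:slopes},
\[
 \Box(\psi^2-4\ph^2)=6-4b^2+16a^2\ge2.
\]
Initially $\ph\le2\eps$ where $\zeta\le6\eps$, and $\psi\ge2\ph+\sigma$ elsewhere. Hence
\begin{equation}\label{eq:window}
 \psi^2\ge4\ph^2+2t-16\eps^2.
\end{equation}
If $T(\hat g_\sigma)\le t_0$, then \eqref{eq:outer} holds with $r_0=1/8$. Theorem~\ref{thm:estimate} shows that $\min\psi\to0$ at the singular time, and \eqref{eq:window} then gives $T(\hat g_\sigma)\le16\eps^2$. We have proved that
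\begin{equation}\label{eq:gap}
 T(\hat g_\sigma)\notin(16\eps^2,t_0].
\end{equation}

For $\sigma=5\eps$, the function $\psi^2-4\ph^2$ is positive initially. So $\psi$ stays bounded away from zero, and $T(\hat g_{5\eps})>t_0$. For small $\sigma$, on the other hand, $T(\hat g_\sigma)\le\sigma^2$. Otherwise we could apply \eqref{eq:survival} on $[0,\sigma^2]$. Initially $\psi=\sigma$ on $\{\ph\le\eps\}$ and $\psi\le2$ everywhere, so
\[
 \int\log\psi\dd\nu_0\le\log\sigma+6\sigma^2\eps^{-2}\log(2/\sigma)=\log\sigma+o(1)\qquad(\sigma\downarrow0).
\]
This contradicts the first inequality in \eqref{eq:survival}.

By lower semicontinuity of $T$, there is a largest $\sigma_*\in(0,5\eps)$ with $T_*:=T(\hat g_{\sigma_*})\le16\eps^2$. Its singularity is of Type I by Theorem~\ref{thm:estimate}. By \eqref{eq:gap}, $T(\hat g_\sigma)>t_0>KT_*$ for $\sigma>\sigma_*$. Dividing the metrics by $T_*$ and reparametrizing $[\sigma_*,5\eps]$ proves (1) and (2).

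For (3), let $x$ lie on a core, and rescale the flow of $\hat g_{\sigma_*}$ about $(x,T_*)$ by factors $\tau_j^{-1}\to\infty$. By Theorem~\ref{thm:estimate} and noncollapsing, a subsequence converges smoothly to a complete doubly warped flow on $\R^3\times S^2$. The conjugate heat flow of Subsection~\ref{sec:tangent} now converges smoothly across the core as well. So the limit is a smooth gradient shrinking soliton.

Work at time $-1$, and let $\beta$ be $\ph$ or $\psi$. Since $w$ is integrable, \eqref{eq:ode} gives
\[
 \int_0^\infty w(\tfrac12-\beta^{-2})=0,\qquad w(\log\beta)_s=\int_s^\infty w(\tfrac12-\beta^{-2}).
\]
As $\beta$ is nondecreasing, either $\beta^2\equiv2$, or $\beta^2\ge2+c$ for large $s$. By \eqref{eq:gradf}, $(\log w)_s\ge-f_s\ge-Cs$ for large $s$, so $\int_s^\infty w\ge cw(s)/s$. In the second case, therefore, $(\log\beta)_s\ge c/s$ and $\beta\to\infty$. In particular $\ph\to\infty$.

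Suppose that $\psi^2\equiv2$. Choose $\sigma_j\downarrow\sigma_*$ so quickly that the metrics $\tau_j^{-1}\hat g_{\sigma_j}(T_*-\tau_j)$ have the same limit. Apply \eqref{eq:survival} to the flow of $\hat g_{\sigma_j}$ on $[T_*-\tau_j,T_*+\tau_j]$. In rescaled units,
\[
 \int\log\psi\dd\nu>\log2,\qquad\int\ph^2\dd\nu\le12.
\]
The second inequality shows that $\psi\to\sqrt2$ in $\nu$-probability. Since $\psi$ is $1$-Lipschitz, its variance is at most $4$, so $\int\psi^2\dd\nu$ is bounded. It follows that $\limsup\int\log\psi\dd\nu\le\log\sqrt2$, a contradiction.

Thus $m\to\infty$, and the curvature tends to zero at infinity by Lemma~\ref{lem:curv}. By Munteanu--Wang \cite{MW}, a complete gradient shrinking soliton whose Ricci curvature tends to zero at infinity is smoothly asymptotic to a cone.
\end{proof}

\section{Dimension three}\label{sec:three}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
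We may assume that $M$ is connected and orientable. Let $T=T(g)<\infty$, and let $g_i\to g$ with $T(g_i)\ge T+c$. We show that the singularity of $g$ is of Type II. All times below lie in $[T/2,T+c/2]$.

The maximum principle gives $R_{\min}(g_i(t))\le3/c$. By \cite[Theorem 12.1]{Per}, the rescalings of these flows at any sequence of points with $R\to\infty$ subconverge to a $\kappa$-solution. The bound on $R_{\min}$ shows that it is noncompact. By Brendle's classification \cite{Bre}, it is a round shrinking cylinder, a quotient of one, or the Bryant soliton.

Call a spacetime point a \emph{tip} if $\Ric\ge\frac14Rg>0$ there. The cylinder has no tips and satisfies $\partial_tR=R^2$. On the Bryant soliton, the maximum of $R$ is independent of time and is attained only at the center, where $\Ric=\frac13Rg$. Arguing by contradiction and compactness, we obtain constants $A$ and $A_\eta$, for each $\eta>0$, that are independent of $i$ and have the following properties.
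\begin{enumerate}
\item[(a)] If $R(x,t)=R_{\max}(t)\ge A$, then $(x,t)$ is a tip or $\partial_tR(x,t)\ge\frac12R(x,t)^2$.
\item[(b)] If $(x,t)$ is a tip with $R(x,t)=1/q\ge A_\eta$, then at time $t-q$ there is a tip with $1/R\le(1+\eta)q$.
\end{enumerate}

Since $R_{\max}(g(t))$ is unbounded, we can choose $s_i\to T$ with $Q_i=R_{\max}(g_i(s_i))\to\infty$. The second alternative in (a) cannot hold throughout $[s_i,s_i+2/Q_i]$, because $R_{\max}$ would blow up. Hence $g_i(\cdot)$ has a tip with $R\ge Q_i$ at some time $t_0$ in this interval.

Fix $\eta<1/4$ and $0<s<T/4$ with $3\eta s<1/A_\eta$. Starting from this tip, apply (b) repeatedly. We get tips with curvatures $1/q_k$ at times $t_k$, where
\[
 t_{k+1}=t_k-q_k,\qquad q_k\le q_0+\eta(t_0-t_k).
\]
For large $i$, we have $q_k\le3\eta s$ as long as $t_k\ge T-2s$, so the iteration can continue. For fixed $i$ the steps $q_k$ are bounded below. Thus some $t_k$ lies in $[T-2s,T-s]$.

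On this interval $g_i(t)\to g(t)$ smoothly. It therefore contains a time at which $R_{\max}(g(t))\ge1/(3\eta s)$, and hence $(T-t)R_{\max}(g(t))\ge1/(3\eta)$. Since $\eta$ is arbitrary, the singularity is of Type II.
\end{proof}

\section{Arbitrary closed manifolds}\label{sec:general}

\subsection{Metrics with point defects}

Let $N$ be a closed $n$-manifold, $n\ge3$, possibly disconnected. Let $P$ contain one point from each component. Let $h_j$ be obtained from a fixed metric on $N$ by scaling the components by factors that tend to infinity, and let $d$ be the $h_j$-distance to $P$.

Let $g_j$ be metrics on a closed connected $n$-manifold $M$. Suppose that, for some $r_j\to0$, the set $\{d>r_j\}$ is identified with an open subset of $M$, and that:
\begin{enumerate}
\item[(H1)] $|g_j-h_j|\to0$ uniformly on $\{d>r_j\}$, and $|\nabla^kg_j|\le Cd^{-k}+o(1)$ on $\{d\ge1\}$ for $k=1,2$, where norms and derivatives refer to $h_j$;
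\item[(H2)] the $g_j$-volume of $M\setminus\{d>r_j\}$ tends to zero;
\item[(H3)] $R(g_j)\ge-o(1)$, and $\|u\|_{2n/(n-2)}^2\le C\int(4|\nabla u|^2+(R+1)u^2)$ for all $u$ on $(M,g_j)$.
\end{enumerate}

\begin{lemma}\label{lem:mu}
If $\tau_j$ stays in a compact subset of $(0,\infty)$, then $\liminf\mu(g_j,\tau_j)\ge0$.
\end{lemma}
\begin{proof}
It suffices to consider $u_j$ with $\int u_j^2=1$ and $\cW(g_j,u_j,\tau_j)\le0$. Put $E_j=\int(4|\nabla u_j|^2+Ru_j^2)$. Jensen's inequality and (H3) give
\[
 \tau_jE_j-C\le\int u_j^2\log u_j^2\le\tfrac n2\log\|u_j\|_{2n/(n-2)}^2\le\tfrac n2\log\big(C(E_j+1)\big).
\]
Thus $E_j$, $\|\nabla u_j\|_2$, $\|u_j\|_{2n/(n-2)}$ and $\int|u_j^2\log u_j^2|$ are bounded.

Let $\chi_j$ vanish off $\{d>r_j\}$, equal one on $\{d\ge\sqrt{r_j}\}$, and be affine in $\log d$ in between. Then $\|\nabla\chi_j\|_n\to0$, so $\|u_j\nabla\chi_j\|_2\to0$ by H\"older's inequality. The volume of $\{\chi_j\ne1\}$ tends to zero by (H2). By the $L^{2n/(n-2)}$ bound, replacing $u_j$ with $\tilde u_j=\chi_ju_j$ therefore changes $\int u_j^2$ and $\int u_j^2\log u_j^2$ by $o(1)$.

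Regard $\tilde u_j$ as a function on $(N,h_j)$, and normalize it in $L^2$. Using (H1), $R(g_j)\ge-o(1)$ and $R(h_j)\to0$, we obtain
\[
 \cW(g_j,u_j,\tau_j)\ge\cW(h_j,\tilde u_j,\tau_j)-o(1)\ge\mu(h_j,\tau_j)-o(1).
\]
The $\mu$-functional of a disjoint union is the minimum over its components. On each component it tends to zero, by scaling and Subsection~\ref{sec:entropy}.
\end{proof}

\begin{proposition}\label{prop:defect}
Suppose in addition that $T(g_j)>1$. Then, along a subsequence, there are diffeomorphisms $F_j:N\to M$ with $\sup|F_j^*g_j(1)-h_j|_{h_j}\to0$. In particular, $N$ is connected.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:mu} and \eqref{eq:epsreg}, $\sup_M|\Rm|(g_j(t))\to0$, uniformly on compact subsets of $(0,1]$. For each fixed $r$, we also have $\mu(g_j(1),\tau)\ge\mu(g_j,1+\tau)\ge-o(1)$ for $0<\tau\le r^2$. So balls of radius $r$ in $g_j(1)$ have volume at least $\kappa_nr^n$ for large $j$. By \cite{CGT}, the injectivity radius of $g_j(1)$ tends to infinity. By Shi's estimates, $g_j(1)$ converges smoothly to the Euclidean metric in normal coordinates about any sequence of points.

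By (H1) and pseudolocality, there is $A$ such that $|\Rm|\le1$ and $|\nabla\Rm|\le Ct^{-1/2}$ on $\{d\ge A\}\times(0,1]$ for large $j$. Integrating the flow equation, and using the decay of the curvature at positive times, gives
\begin{equation}\label{eq:exterior}
 |g_j(1)-h_j|\to0\quad\text{uniformly on }\{d\ge A\}.
\end{equation}
Integrating the evolution of the Christoffel symbols shows that the difference of the two connections is bounded on this set.

Fix $p\in P$. Let $e_j$ be an $h_j$-normal chart at $p$. Let $\hat e_j$ be a $g_j(1)$-normal chart centered at a point of $e_j(\mathcal A)$, where $\mathcal A=\{A<|x|<4A\}$. The maps $G_j=\hat e_j^{-1}\circ e_j$ are defined on $\mathcal A$ for large $j$ and are bounded in $C^2$. By \eqref{eq:exterior}, they subconverge in $C^1$ to a local isometry. Since $\mathcal A$ is connected, this is a rigid motion. After composing $\hat e_j$ with it, we may assume that it is the identity.

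Let $\chi$ be a cutoff that vanishes for $|x|\le2A$ and equals one for $|x|\ge3A$. Near each $p$, define
\[
 F_j(e_j(x))=\hat e_j\big(x+\chi(x)(G_j(x)-x)\big),\qquad|x|<4A.
\]
On $\{d\ge3A\}$, let $F_j$ be the given identification. Then $F_j:N\to M$ is smooth and $|F_j^*g_j(1)-h_j|\to0$. So $F_j$ is a covering map. If it has $k_j$ sheets, then
\[
 k_j\vol(M,g_j(1))=(1+o(1))\vol(N,h_j).
\]
But $\vol(M,g_j(1))\ge(1-o(1))\vol(N,h_j)$ by \eqref{eq:exterior}. Hence $k_j=1$ for large $j$.
\end{proof}

\subsection{A path with a gap}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix normal coordinates $x$ on a ball in $U$ centered at $p$. Fix a cutoff $0\le\chi\le1$ that is supported in this ball and equals one near $p$. For small $\eps>0$ and $0\le\sigma\le1$, put
\[
 r=|x|,\quad q=(\eps^3+r^2)^{1/2},\quad z=(\eps/q)^{n-2},\quad w=1+\sigma\chi z,\quad g_{\eps,\sigma}=w^{4/(n-2)}h.
\]
All constants below are independent of $\eps$ and $\sigma$.

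The function $z$ is superharmonic for the Euclidean metric, and $r|z_r|\le(n-2)z$. On radial functions, $\Delta_h$ differs from the Euclidean Laplacian by $O(r)\partial_r$. Hence $\Delta_hw\le Cw$. With $c_n=4(n-1)/(n-2)\le8$, it follows that
\begin{equation}\label{eq:scal}
 R(g_{\eps,\sigma})=w^{-\frac{n+2}{n-2}}(-c_n\Delta_hw+R_hw)\ge-C.
\end{equation}
Apply the Sobolev inequality of $h$ to $wu$. Conformal covariance of $-c_n\Delta+R$ and the inequality $w\ge1$ give
\begin{equation}\label{eq:sobolev}
 \|u\|_{2n/(n-2)}^2\le C\int\big(4|\nabla u|^2+(R+C_0)u^2\big)\quad\text{on }(M,g_{\eps,\sigma}),
\end{equation}
where $C_0$ is chosen so that $R+C_0\ge1$.

Let $\cO_\eps$ be the union of the $C^2$ balls of radius $\theta(\eps)$ about the metrics $g_{\eps,\sigma}$, $0\le\sigma\le1$. This set is open and connected. We take $\theta(\eps)$ so small that \eqref{eq:scal} and \eqref{eq:sobolev} persist with doubled constants, and that the perturbation contributes $o(1)$ to the estimates below. Then (H3) holds for $\ell^{-2}g$ whenever $g\in\cO_\eps$ and $\ell\to0$. We check (H1) and (H2), as $\eps\to0$, at two different scales $\ell$.

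\emph{The scale $\ell=\eps^{1/4}$.} Take $N=M$ with the metric $\ell^{-2}h$, and remove the ball $r\le\eps^{1/2}$. Outside this ball $w\to1$ uniformly, and $|\nabla^kw|\le Cr^{-k}$. This gives (H1). The ball has volume at most
\[
 C\eps^{n/2}+C\eps^{2n}\int_{\R^n}q^{-2n}\dd x\le C\eps^{n/2}=o(\ell^n),
\]
which gives (H2).

Now let $\eps_j\to0$ and $g_j\in\cO_{\eps_j}$, with $T(g_j)>\eps_j^{1/2}$. By Proposition~\ref{prop:defect}, a subsequence of the metrics $g_j(\eps_j^{1/2})$ converges uniformly to $h$, after pulling back by diffeomorphisms. By Subsection~\ref{sec:stability}, along this subsequence $T(g_j)>T'$, and $g_j(T')$ is eventually isometric to a metric in $\cV$. It follows that (1) holds for $\cO=\cO_\eps$ whenever $\eps$ is sufficiently small.

\emph{The scale $\ell=\eps^{3/4}$, for $\sigma=1$.} The metric $k_\eps=\eps^4q^{-4}|dx|^2$ extends to a round metric of radius $\eps^{1/2}/2$ on $S^n=\R^n\cup\{\infty\}$. The $k_\eps$-distance from $x$ to $\infty$ is
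\[
 d_\eps(x)=\int_r^\infty\frac{\eps^2\dd y}{\eps^3+y^2},
\]
which is comparable to $\eps^2/q$. Take $N=M\sqcup S^n$, with the metrics $\ell^{-2}h$ and $\ell^{-2}k_\eps$, and $P=\{p,\infty\}$. Before rescaling, remove the balls of radius $\eps^{7/8}=o(\ell)$ about these two points. What remains of $S^n$ is a coordinate ball whose radius in $x$ is comparable to $\eps^{9/8}$. We identify it with the same coordinate ball in $M$. It is disjoint from the other remaining piece.

On the outer piece $w\to1$, and (H1) holds as before. On the inner piece $z\to\infty$, so $|g_{\eps,1}-k_\eps|_{k_\eps}\to0$. Each coordinate derivative of either metric costs at most a factor $C/q$, and a $k_\eps$-unit vector has coordinate length $q^2/\eps^2$. Therefore $|\nabla^ig_{\eps,1}|_{k_\eps}\le C(q/\eps^2)^i\le Cd_\eps^{-i}$ for $i=1,2$, which gives (H1). The annulus between the two pieces has volume at most
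\[
 C\int_{c\eps^{9/8}}^{\eps^{7/8}}(1+\eps^{2n}r^{-2n})r^{n-1}\dd r\le C\eps^{7n/8}=o(\ell^n),
\]
which gives (H2). Since $N$ is disconnected, Proposition~\ref{prop:defect} shows that $T(g_{\eps,1})\le\eps^{3/2}$ for all small $\eps$.

Fix such an $\eps$, with $\eps^{1/2}\le\eta$. The set of $\sigma$ for which $T(g_{\eps,\sigma})\le\eta$ is closed, contains $1$, and does not contain $0$. Let $\sigma_*$ be its minimum. By (1), the path $\sigma\mapsto g_{\eps,\sigma\sigma_*}$ satisfies (2).
\end{proof}

\end{document}
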